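\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\Ploc}{P^{\mathrm{loc}}}
\newcommand{\Pthin}{P^{\mathrm{thin}}}
\newcommand{\Prough}{P^{\mathrm{rough}}}
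\newcommand{\Ptail}{P^{\mathrm{tail}}}

\title[The optimal scale in metric cotype]{The Optimal Scale in the Metric Cotype
Inequality via Iterated Smoothing and Localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Banach space of Rademacher cotype $q$ satisfies the
metric cotype $q$ inequality at the scale $m=O(n^{1/2+\kappa})$, for every
$\kappa>0$. For each $q\geq2$ we construct a space of cotype $q$ in which
no scale $n^{1/2+o(1)}$ suffices. In particular, cotype $2$ does not imply
sharp metric cotype $2$, which answers the quadratic case of a question of
Mendel and Naor in the negative. More precisely, for all $m\geq\sqrt n$ we
determine the order of the logarithm of the worst constant in the
inequality. The upper bound applies the cotype inequality repeatedly along
a tree of coordinate blocks. The lower bounds use norms built from
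localized functions of few coordinates.
\end{abstract}

\maketitle

\section{Introduction and main results}

A Banach space $X$ has Rademacher cotype $q\in[2,\infty)$ when, for some
$C<\infty$, all finite families $x_1,\ldots,x_J\in X$ obey
\begin{equation}\label{eq:cotype}
 \Bigl(\sum_{j=1}^J\norm{x_j}^q\Bigr)^{1/q}
 \leq C\Bigl(\E\Bigl\|\sum_{j=1}^J\sigma_jx_j\Bigr\|^q\Bigr)^{1/q}.
\end{equation}
Throughout, $\sigma_1,\sigma_2,\ldots$ are independent uniform signs. The
least such $C$ is denoted by $C_q(X)$.

Mendel and Naor \cite{MN} characterized this property by an inequality on
the discrete torus. Let $m\geq2$ be even and $1\leq p\leq q$. We write
$\Gamma_q^{(p)}(X;m,n)$ for the least $\Gamma$ such that every
$f:\Z_m^n\to X$ satisfies
\begin{equation}\label{eq:metric-cotype}
 \sum_{j=1}^n\E_x\norm{f(x+\tfrac m2e_j)-f(x)}^p
 \leq\Gamma^pm^pn^{1-p/q}\,\E_{x,\varepsilon}\norm{f(x+\varepsilon)-f(x)}^p,
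\end{equation}
with $x\in\Z_m^n$ and $\varepsilon\in\{-1,0,1\}^n$ independent and uniform.
The case $p=q$ is the metric cotype $q$ inequality, and $p<q$ gives its
weak variants. The scaling parameter $m_q^{(p)}(X;n,\Gamma)$ is the least
even $m$ with $\Gamma_q^{(p)}(X;m,n)\leq\Gamma$. It is never smaller than
$n^{1/q}/\Gamma$ when $X\neq\{0\}$ \cite[Lemma~2.3]{MN}. Following
\cite{EMN}, one says that $X$ has \emph{sharp} metric cotype $q$ if
$m_q^{(q)}(X;n,\Gamma)=O(n^{1/q})$ for some fixed $\Gamma$.

Mendel and Naor obtained the scale $n^{1/q}$ for $K$-convex spaces of
cotype $q$, and the scale $n^{2+1/q}$ in general. They asked whether
$n^{1/q}$ always suffices \cite[Section~8, item~1]{MN}. Giladi, Mendel, and
Naor \cite{GMN} lowered the general bound to $n^{1+1/q}$, and showed that
their smoothing and approximation scheme cannot go below $n^{1/2+1/q}$.
Theirs is the best general bound known to us. (The bibliography of
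\cite{KS} lists a work of Mendel entitled \emph{Improved scaling in the
metric cotype inequality}, which we have not seen.)

There has been recent progress in both directions. Cheng, Wang, and Xiang
\cite{CWX} found the order of the torus inequality for $L_1$ and deduced
that $L_1$ has sharp metric cotype $2$. Jiao, Luo, and Wu \cite{JLW} then
proved sharp metric cotype $2$ for the trace class $S_1$. On the other
hand, Cheng and Liu \cite[Proposition~2.1]{CL} proved that the
Lipschitz-free space over the snowflake $(c_0,\norm{x-y}_\infty^\vartheta)$
has cotype $q$ whenever $0<\vartheta<1-2/q$. Testing
\eqref{eq:metric-cotype} on the snowflaked torus in that space forces
$m\gtrsim n^{1/(q(1-\vartheta))}$. Hence the question of Mendel and Naor
has a negative answer for $q>2$. These results leave the optimal exponent
of $n$ between $1/2$ and $1+1/q$, and they do not decide whether the
theorems for $L_1$ and $S_1$ extend to all spaces of cotype $2$.

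We settle both points. For $n\geq2$ and even $m\geq2$, put
\begin{equation}\label{eq:Lambda}
 K=\max\Bigl\{1,\frac m{\sqrt n}\Bigr\},\qquad
 \tau=\frac{\log n}{\log(2K)},\qquad
 \Lambda_q(m,n)=
 \begin{cases}
  \min\{\tau,\sqrt{\log n}\},&q=2,\\
  \log(1+\tau),&q>2.
 \end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Let $2\leq q<\infty$.
\begin{enumerate}
\item[(i)] If $X$ has cotype $q$, then there is $C<\infty$, depending only
on $q$ and $C_q(X)$, such that for all $1\leq p\leq q$, all $n\geq2$, and
all even $m\geq\sqrt n$,
\[
 \Gamma_q^{(p)}(X;m,n)\leq C\exp\bigl(C\Lambda_q(m,n)\bigr).
\]
\item[(ii)] There are a separable reflexive Banach space $X_q$ of cotype
$q$ and $c=c(q)>0$ such that for all $1\leq p\leq q$, all $n\geq2$, and all
even $m\geq2$,
\[
 \Gamma_q^{(p)}(X_q;m,n)\geq c\exp\bigl(c\Lambda_q(m,n)\bigr).
\]
\end{enumerate}
\end{theorem}

At $m\asymp\sqrt n$, the worst constant is therefore
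$\exp(\Theta(\sqrt{\log n}))$ for $q=2$ and $(\log n)^{\Theta(1)}$ for
$q>2$. To express the result in terms of the scaling parameter, set
$\mathsf G_2(\kappa)=e^{1/\kappa}$, and $\mathsf G_q(\kappa)=1+1/\kappa$
for $q>2$.

\begin{corollary}\label{cor:scale}
Let $2\leq q<\infty$, $1\leq p\leq q$, and $\kappa>0$, and let $C,c$ be as
in Theorem~\ref{thm:main}. Every Banach space $X$ of cotype $q$ satisfies
\[
 m_q^{(p)}\bigl(X;n,C\,\mathsf G_q(\kappa)^C\bigr)\leq3n^{1/2+\kappa}
 \qquad(n\geq2).
\]
If $\Gamma<c\,\mathsf G_q(\kappa)^{c/2}$, then
$m_q^{(p)}(X_q;n,\Gamma)>n^{1/2+\kappa}$ for all large $n$. In particular,
$X_2$ has cotype $2$ but does not have sharp metric cotype $2$.
\end{corollary}

Thus the optimal exponent is $1/2$ for every $q$, and it is not attained.
The upper bound also has a two-term form that holds for all $m$ and $n$.

\begin{corollary}\label{cor:two-term}
Let $X$ have cotype $q$, and let $1\leq p\leq q$ and $\kappa>0$. There is
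$C=C(q,C_q(X),\kappa)$ such that, for all $n\geq1$, all even $m\geq2$, and
all $f:\Z_m^n\to X$,
\begin{multline}\label{eq:two-term}
 \Bigl(\sum_{j=1}^n\E_x\norm{f(x+\tfrac m2e_j)-f(x)}^p\Bigr)^{1/p}\\
 \leq C\bigl(mn^{1/p-1/q}+m^{1-2/q+\kappa}n^{1/p}\bigr)
 \bigl(\E_{x,\varepsilon}\norm{f(x+\varepsilon)-f(x)}^p\bigr)^{1/p}.
\end{multline}
This fails for $\kappa=0$ when $X=X_q$. Moreover, if
$(c_0,\norm{x-y}_\infty^\vartheta)$ embeds bi-Lipschitzly into a space of
cotype $q$, then $\vartheta\leq1-2/q$.
\end{corollary}

For $q=2$ and $p\leq2$, inequality \eqref{eq:two-term} is the $L_1$
inequality of \cite[Theorem~1.1]{CWX} with an extra factor $m^\kappa$ in the
second term. So that inequality extends to every space of cotype $2$ at this
price, and some loss is unavoidable. The last assertion shows that the
threshold $1-2/q$ in \cite{CL} cannot be raised by any choice of target. We
do not match the constants $c$ and $C$ in Theorem~\ref{thm:main}, and for
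$m<\sqrt n$ we do not determine the best subpolynomial factor in
\eqref{eq:two-term}.

Here is an outline of the proofs. For the upper bound, we smooth $f$ along
$l$ disjointly supported copies of a direction $y$. Cotype bounds the
derivative along $y$ by $l^{-1/q}$ times the derivative along the sum of the
copies, and we repeat the step with this sum in place of $y$. The kernels
have low-dimensional support, and the smoothing errors are controlled by
the inductive hypothesis itself. Since cotype is used many times, the
barrier in \cite{GMN} does not apply. Each step loses a constant factor,
and about $\Lambda_q$ steps are needed.

The lower bound shows that these losses are real. We norm the signed
measures on the torus by test functions that depend on $k$ coordinates, up
to a factor that localizes them near a few points. Localization ensures
that many such functions can be replaced, up to a harmless error, by
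functions of one common set of $k'$ coordinates. Here $k'$ depends on $k$
but not on the number of functions. Giving the weight $2^{-h}$ to the
$h$-th term of the sequence $1,k,k',\ldots$ keeps the cotype constant
bounded, and gains a factor $2$ for each term below $n$.

Section~\ref{sec:smoothing} develops the smoothing, and
Section~\ref{sec:localization} the localization. The results above are
proved in Section~\ref{sec:proofs}. We write $[n]=\{1,\ldots,n\}$ and
\[
 \alpha=1-\frac2q .
\]

\section{Iterated smoothing}\label{sec:smoothing}

In this section $X$ has cotype $q$, $1\leq p\leq q$, and $f:\Z_m^n\to X$ is
fixed. Put
$D=(\E_{x,\varepsilon}\norm{f(x+\varepsilon)-f(x)}^p)^{1/p}$.

\subsection{A symmetric seminorm on measures}

As in \cite{CWX}, we extend $f$ to be constant on cells:
$F(z)=f(\lfloor z\rfloor)$ for $z\in\R^n$, with integer parts reduced
modulo $m$. Let $z$ be uniform on $[0,m)^n$, and let $O$ be an independent
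uniformly random signed permutation matrix. For a finite signed Borel
measure $\mu$ on $\R^n$, define
\[
 N(\mu)=\Bigl(\E_{z,O}\Bigl\|\int F(z+Oy)\,d\mu(y)\Bigr\|^p\Bigr)^{1/p}.
\]
This seminorm is invariant under translations and signed permutations, and
it satisfies Minkowski's integral inequality. In particular,
$N(\mu*\nu)\leq N(\mu)$ for every probability measure $\nu$. Also,
\begin{equation}\label{eq:long}
 \sum_{j=1}^n\E_x\norm{f(x+\tfrac m2e_j)-f(x)}^p
 =n\,N(\delta_{me_1/2}-\delta_0)^p .
\end{equation}

\begin{lemma}\label{lem:seminorm}
There is $B\geq3$, depending only on $q$ and $C_q(X)$, such that
\begin{equation}\label{eq:N-cotype}
 \sum_iN(\mu_i)^q\leq B^q\,\E N\Bigl(\sum_i\sigma_i\mu_i\Bigr)^q
\end{equation}
for every finite family of measures. Moreover,
\begin{equation}\label{eq:N-local}
 N(\delta_y-\delta_0)\leq3D(1+\norm y_\infty)\qquad(y\in\R^n).
\end{equation}
\end{lemma}

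\begin{proof}
The first assertion says that $L_p(X)$ has cotype $q$. Indeed, for
$h_i\in L_p(X)$, Minkowski's inequality, \eqref{eq:cotype}, and Kahane's
inequality give
\[
 \Bigl(\sum_i\norm{h_i}_{L_p(X)}^q\Bigr)^{1/q}
 \leq\Bigl\|\Bigl(\sum_i\norm{h_i}_X^q\Bigr)^{1/q}\Bigr\|_{L_p}
 \leq B\Bigl(\E\Bigl\|\sum_i\sigma_ih_i\Bigr\|_{L_p(X)}^p\Bigr)^{1/p},
\]
and $p\leq q$.

For \eqref{eq:N-local}, it suffices to prove the bound $3D$ when
$\norm y_\infty\leq1$. Then
$J=\lfloor z+Oy\rfloor-\lfloor z\rfloor$ lies in $\{-1,0,1\}^n$ and is
independent of $\lfloor z\rfloor$, and its law is invariant under changes
of sign of the coordinates. Independently for each $i$, choose a triple
$(\varepsilon_i^1,\varepsilon_i^2,\varepsilon_i^3)$ as follows. If $J_i=0$,
take a random ordering of $(1,0,-1)$. Otherwise take a random ordering of
$(J_i,0,0)$ or of $(J_i,J_i,-J_i)$, each with probability $1/2$. Then
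$J=\varepsilon^1+\varepsilon^2+\varepsilon^3$. Conditionally on
$(|J_i|)_{i\leq n}$, each $\varepsilon^a$ is uniform on $\{-1,0,1\}^n$. The
triangle inequality in $L_p(X)$ gives the bound $3D$.
\end{proof}

\subsection{Smoothing along disjoint copies}

Let $g$ be a standard Gaussian variable. For $y\in\R^n$ and $s>0$, define
measures $\gamma_s^y$ and $\dot\gamma_s^y$ by
\[
 \int\phi\,d\gamma_s^y=\E\,\phi(sgy),\qquad
 \int\phi\,d\dot\gamma_s^y=s^{-1}\E[g\,\phi(sgy)].
\]
Differentiating the Gaussian density gives
\begin{equation}\label{eq:ftc}
 (\delta_{ty}-\delta_0)*\gamma_s^y=\int_0^t\delta_{uy}*\dot\gamma_s^y\,du .
\end{equation}

Let $1\leq k\leq n$. We say that $(k,s)$ \emph{has bounds} $(a,b)$ if, for
every $I\subseteq[n]$ with $|I|=k$ and every $y\in[-1,1]^n$ supported in
$I$, there is a probability measure $\Theta$, carried by the vectors that
vanish on $I$, such that
\[
 N(\dot\gamma_s^y*\Theta)\leq a,\qquad
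 N(\delta_0-\Theta)\leq b,\qquad
 N(\delta_0-\gamma_s^y*\Theta)\leq b .
\]
In that case, convolving $\delta_{ty}-\delta_0$ with the two summands of
$\delta_0=\gamma_s^y*\Theta+(\delta_0-\gamma_s^y*\Theta)$ and using
\eqref{eq:ftc}, we find that
\begin{equation}\label{eq:bounds-use}
 N(\delta_v-\delta_0)\leq a\norm v_\infty+2b
 \quad\text{whenever $v$ has at most $k$ nonzero coordinates.}
\end{equation}

\begin{lemma}\label{lem:step}
For every $k\leq n$, the pair $(k,1)$ has bounds $(6D,6D)$. If $kl\leq n$
and $(kl,s)$ has bounds $(a,b)$, then $(k,s\sqrt l)$ has bounds
$(Bl^{-1/q}a,\ 3b+lsa)$.
\end{lemma}

\begin{proof}
For the first assertion take $\Theta=\delta_0$. Since $\E g=0$,
\eqref{eq:N-local} gives $N(\dot\gamma_1^y)\leq3D\,\E|g|(1+|g|)\leq6D$.
Similarly $N(\delta_0-\gamma_1^y)\leq6D$.

For the second, choose disjoint $k$-element sets $I_1=I,I_2,\ldots,I_l$, and
transport $y$ by bijections $I\to I_i$ to vectors $y_1=y,y_2,\ldots,y_l$.
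Put $Y=\sum_iy_i$ and $s'=s\sqrt l$. Let $\Theta'$ be the measure provided
by the hypothesis for $Y$ and $\bigcup_iI_i$, and set
\[
 \Theta=\gamma_{s'}^{y_2}*\cdots*\gamma_{s'}^{y_l}*\Theta'.
\]
This measure is carried by the vectors that vanish on $I$. Let $\mu_i$ be
obtained from $\gamma_{s'}^{y_1}*\Theta$ by replacing the factor
$\gamma_{s'}^{y_i}$ with $\dot\gamma_{s'}^{y_i}$. Thus
$\mu_1=\dot\gamma_{s'}^y*\Theta$.

Signed permutations of the coordinates in $\bigcup_iI_i$ fix $\Theta'$.
Exchanging $I_1$ with $I_i$ therefore sends $\mu_1$ to $\mu_i$. Changing all
signs in $I_i$ sends $\mu_i$ to $-\mu_i$ and fixes the other $\mu_j$. Hence
\eqref{eq:N-cotype} reads
\[
 l^{1/q}N(\mu_1)\leq B\,N(\mu_1+\cdots+\mu_l).
\]
Let $g_1,\ldots,g_l$ be independent copies of $g$, and put
$\bar g=l^{-1/2}\sum_ig_i$. Then
\[
 \frac1{s'}\sum_ig_i=\frac{\bar g}s,\qquad
 s'\sum_ig_iy_i=s\bar gY+s'\sum_i\Bigl(g_i-\frac{\bar g}{\sqrt l}\Bigr)y_i,
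\]
and the last summand is independent of $\bar g$. If $\nu$ is its law, then
$\sum_i\mu_i=\dot\gamma_s^Y*\Theta'*\nu$. Consequently
$N(\mu_1)\leq Bl^{-1/q}a$.

Finally, both $\Theta$ and $\gamma_{s'}^y*\Theta$ have the form
$\Pi*\Theta'$, where $\Pi$ is the law of a vector with at most $kl$ nonzero
coordinates and supremum norm at most $s'\max_i|g_i|$. Since
$\E\max_i|g_i|\leq\sqrt l$, \eqref{eq:bounds-use} for the pair $(kl,s)$
gives
\[
 N(\delta_0-\Pi*\Theta')\leq N(\delta_0-\Pi)+N(\delta_0-\Theta')
 \leq(lsa+2b)+b.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:iteration}
Let $1\leq d\leq n$ be an integer and let $H\geq4$. There is an integer
$r\geq0$ such that
\begin{equation}\label{eq:iteration}
 N(\delta_{te_1}-\delta_0)\leq12(2B)^r\bigl(td^{-1/q}+Hd^{\alpha/2}\bigr)D
 \qquad(t\geq0),
\end{equation}
and $r\leq1+2\log d/\log H$. If $q>2$, then also
\[
 r\leq1+\frac{\log(1+\log d/\log H)}{\log(1+\alpha/2)} .
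\]
\end{proposition}

\begin{proof}
Put $k_0=1$. As long as $k_{i-1}\leq d/2$, define
\[
 l_i=\bigl\lfloor\min\{Hk_{i-1}^{\alpha/2},\,d/k_{i-1}\}\bigr\rfloor\geq2,
 \qquad k_i=l_ik_{i-1}.
\]
The process stops at an index $r$ with $d/2<k_r\leq d$. Write
$d_i=k_r/k_i$. By Lemma~\ref{lem:step} and downward induction,
$(k_i,\sqrt{d_i})$ has bounds $(a_i,b_i)$, where
\[
 a_i=6DB^{r-i}d_i^{-1/q},\qquad b_r=6D,\qquad
 b_{i-1}=3b_i+6DB^{r-i}l_id_i^{\alpha/2}.
\]
We have $l_id_i^{\alpha/2}\leq Hd^{\alpha/2}$ and $B\geq3$, so
$b_0\leq6DB^r(1+r)Hd^{\alpha/2}$. Now \eqref{eq:bounds-use} with $k=1$ gives
\eqref{eq:iteration}.

If the minimum defining $l_i$ equals $d/k_{i-1}$, then $k_i>d/2$ and $i=r$.
Hence $k_i\geq\sqrt H\,k_{i-1}^{1+\alpha/2}$ for $1\leq i<r$. When $r\geq2$,
it follows that
\[
 \log d\geq\log k_{r-1}\geq\tfrac12\log H\sum_{j=0}^{r-2}(1+\alpha/2)^j .
\]
This gives both estimates for $r$.
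\end{proof}

\section{Localized test functions}\label{sec:localization}

We identify $V=\Z_m^n$ with the subgroup $(m^{-1}\Z/\Z)^n$ of $\T^n$, where
$\T=\R/\Z$, and write $|t|$ for the distance from $t\in\T$ to $0$. Two
points of $V$ are \emph{adjacent} if all their coordinates differ by at most
$1/m$. They are \emph{opposite} if they differ by $1/2$ in one coordinate
and agree in the others. We regard $\mu\in\R^V$ as a signed measure, with
$\norm\mu_1=\sum_x|\mu(x)|$ and $\ip f\mu=\sum_xf(x)\mu(x)$. For a given
finite family $(\mu_j)$ in $\R^V$ we always write
\[
 \Sigma=\sum_j\sigma_j\mu_j .
\]
In a Hilbert space, Khintchine's inequality gives
$(\sum_j\norm{h_j}^2)^{1/2}\leq2\E\|\sum_j\sigma_jh_j\|$. With Minkowski's
inequality, this yields
\begin{equation}\label{eq:L1-cotype}
 \Bigl(\sum_j\norm{h_j}_{L_1(\mathcal H)}^2\Bigr)^{1/2}
 \leq\Bigl\|\Bigl(\sum_j\norm{h_j}_{\mathcal H}^2\Bigr)^{1/2}\Bigr\|_{L_1}
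 \leq2\,\E\Bigl\|\sum_j\sigma_jh_j\Bigr\|_{L_1(\mathcal H)}
\end{equation}
for functions with values in a Hilbert space $\mathcal H$.

A \emph{Gaussian observation} of $x\in V$ is the vector $w\in\C^n$ with
$w_j=e^{2\pi ix_j}+g_j$, where the $g_j$ are independent standard Gaussian
vectors in $\R^2=\C$. For $S\subseteq[n]$, let $\zeta_S(x,\cdot)$ be the
density of $w_S=(w_j)_{j\in S}$, and put
\[
 d_S(x,x')=\Bigl(\sum_{j\in S}|e^{2\pi ix_j}-e^{2\pi ix'_j}|^2\Bigr)^{1/2}.
\]
For adjacent points, $d_S\leq2\pi\sqrt{|S|}/m$. We use the standard Gaussian
formulas
\begin{equation}\label{eq:gauss}
 \begin{gathered}
 \int|\zeta_S(x,w)-\zeta_S(x',w)|\,dw=2\,\Pp(|g|\leq d_S/2)\leq d_S,\\
 \int\sqrt{\zeta_S(x,w)\zeta_S(x',w)}\,dw=e^{-d_S^2/8},
 \end{gathered}
\end{equation}
in which $d_S=d_S(x,x')$ and $g$ is a real standard Gaussian variable.

\subsection{A regularity lemma}\label{sec:regularity}

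This subsection is used for $q=2$. Fix $R\geq2$. The kernels
\[
 \mathsf k_T=\exp\bigl(-d_{[n]\setminus T}^2/R^2\bigr)\qquad(T\subseteq[n])
\]
are positive semidefinite on $V$. Choose unit vectors $\Phi(x)$ in a Hilbert
space $\mathcal H$ with $\ip{\Phi(x)}{\Phi(x')}=\mathsf k_\emptyset(x,x')$.
Define
\[
 U_S\mu=\sum_{x\in V}\mu(x)\zeta_S(x,\cdot)\Phi(x)\in L_1(\C^S;\mathcal H),
 \qquad W_k(\mu)=\max_{|S|\leq k}\norm{U_S\mu}.
\]
Integrating out coordinates shows that $\norm{U_S\mu}$ increases with $S$.
The factor $\Phi$ provides the localization. It allows us to replace the
maximum over $S$ by one larger set. We do this by an energy increment, in
the spirit of weak regularity \cite{FK} and of correlation rounding
\cite{RT}.

\begin{lemma}\label{lem:regularity}
Let $0<\eta\leq1$, $L=64R^2\eta^{-4}$, and $k\geq1$. For every probability
measure $\nu$ on $V$ there is $T\subseteq[n]$ with $|T|\leq Lk$ such that
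\begin{equation}\label{eq:regularity}
 W_k(u\nu)\leq\norm{U_T(u\nu)}+\eta\norm u_{L_2(\nu)}
 \qquad(u:V\to\R).
\end{equation}
Consequently, every finite family $(\mu_j)$ in $\R^V$ satisfies
\begin{equation}\label{eq:W-cotype}
 \Bigl(\sum_jW_k(\mu_j)^2\Bigr)^{1/2}
 \leq2\,\E\bigl[W_{Lk}(\Sigma)+\eta\norm\Sigma_1\bigr].
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ have law $\nu$, and let $w$ be a Gaussian observation of $\xi$.
Then $\norm{U_S(u\nu)}=\E\norm{\E[u(\xi)\Phi(\xi)\mid w_S]}$. With
$\bar\zeta_S=\sum_x\nu(x)\zeta_S(x,\cdot)$, define a probability measure on
$V\times V$ by
\[
 \lambda_S(x,x')=\E\bigl[\Pp(\xi=x\mid w_S)\,\Pp(\xi=x'\mid w_S)\bigr]
 =\nu(x)\nu(x')\int\frac{\zeta_S(x,w)\zeta_S(x',w)}{\bar\zeta_S(w)}\,dw .
\]

Let $T\subseteq T'$ and $I=T'\setminus T$. We need two facts. First, for
every Hilbert-valued function $\Psi$ on $V$, orthogonality of martingale
increments gives
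\begin{equation}\label{eq:increment}
 \int\ip{\Psi(x)}{\Psi(x')}\,d(\lambda_{T'}-\lambda_T)
 =\E\norm{\E[\Psi(\xi)\mid w_{T'}]-\E[\Psi(\xi)\mid w_T]}^2\geq0 .
\end{equation}
Second, for fixed $w_T$, the Cauchy--Schwarz inequality and
\eqref{eq:gauss} give
\[
 \int\frac{\zeta_I(x,w_I)\zeta_I(x',w_I)}{\bar\zeta_{T'}(w_T,w_I)}\,dw_I
 \geq\frac{e^{-d_I(x,x')^2/4}}{\bar\zeta_T(w_T)} .
\]
Therefore $\lambda_{T'}\geq e^{-d_I^2/4}\lambda_T$ pointwise.

Define the energy $\mathcal E(T)=\int\mathsf k_T\,d\lambda_T\in[0,1]$. Then
$\mathcal E(T')-\mathcal E(T)=E_1+E_2$, where
\[
 E_1=\int\mathsf k_{T'}\,d(\lambda_{T'}-\lambda_T),\qquad
 E_2=\int\mathsf k_{T'}\bigl(1-e^{-d_I^2/R^2}\bigr)\,d\lambda_T .
\]
Both terms are nonnegative, the first by \eqref{eq:increment}. Since
$R\geq2$, concavity gives $1-e^{-t/4}\leq(R^2/4)(1-e^{-t/R^2})$ for
$t\geq0$. Using the second fact, we obtain
\begin{equation}\label{eq:variation}
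 \begin{split}
 \int\mathsf k_{T'}\,d|\lambda_{T'}-\lambda_T|
 &=E_1+2\int\mathsf k_{T'}\,d(\lambda_T-\lambda_{T'})_+\\
 &\leq E_1+\frac{R^2}2E_2\leq R^2\bigl(\mathcal E(T')-\mathcal E(T)\bigr).
 \end{split}
\end{equation}

Starting from the empty set, adjoin sets of size at most $k$ as long as
doing so raises the energy by more than $1/L$. We end with a set $T$ such
that $|T|\leq Lk$ and $\mathcal E(T\cup S)-\mathcal E(T)\leq1/L$ whenever
$|S|\leq k$. Fix such an $S$, put $T'=T\cup S$, and consider the seminorm
\[
 e(u)=\E\norm{\E[u(\xi)\Phi(\xi)\mid w_{T'}]-\E[u(\xi)\Phi(\xi)\mid w_T]}.
\]
Clearly $e(u)\leq2\norm u_{L_1(\nu)}$. Since
$0\leq\mathsf k_\emptyset\leq\mathsf k_{T'}$, \eqref{eq:increment} and
\eqref{eq:variation} also give
\[
 e(u)\leq RL^{-1/2}\norm u_\infty=\frac{\eta^2}8\norm u_\infty .
\]
If $\norm u_{L_2(\nu)}=1$, split $u$ according to whether $|u|\leq4/\eta$.
The two bounds give $e(u)\leq\eta/2+\eta/2$. As
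$\norm{U_S(u\nu)}\leq\norm{U_{T'}(u\nu)}\leq\norm{U_T(u\nu)}+e(u)$, this
proves \eqref{eq:regularity}.

For \eqref{eq:W-cotype}, write $(\sum_j\mu_j^2)^{1/2}=M\nu$, with $M\geq0$
and $\nu$ a probability measure, and write $\mu_j=u_j\nu$. Then
$\sum_j\norm{u_j}_{L_2(\nu)}^2=M^2$, so
\[
 \Bigl(\sum_jW_k(\mu_j)^2\Bigr)^{1/2}
 \leq\Bigl(\sum_j\norm{U_T\mu_j}^2\Bigr)^{1/2}+\eta M .
\]
Apply \eqref{eq:L1-cotype} to each term.
\end{proof}

\subsection{Graded families of seminorms}

For the rest of this section $q>2$, and $c,C>0$ denote constants that
depend only on $q$. Let $(P_l)_{l\geq1}$ be a nondecreasing, pointwise
bounded sequence of seminorms on $\R^V$. We call it \emph{$A$-admissible}
if, for all finite families $(\mu_j)$ and all positive integers $l_j$,
\begin{equation}\label{eq:admissible}
 \Bigl(\sum_jP_{l_j}(\mu_j)^2\Bigr)^{1/2}\leq A\,\E P_l(\Sigma),
 \qquad l=\sum_jl_j .
\end{equation}
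For a scalar sequence $(b_l)_{l\geq1}$, put
\[
 \norm{(b_l)}_*=\Bigl(\sum_{l\in\{1,2,4,\ldots\}}l^{1-q/2}|b_l|^q\Bigr)^{1/q}.
\]
The next lemma is a direct form of the Lions--Peetre interpolation between
$\ell_2$-sums and $\ell_\infty$-sums \cite{LP}.

\begin{lemma}\label{lem:graded}
If $(P_l)$ is $A$-admissible, then the seminorm
$\mu\mapsto\norm{(P_l(\mu))}_*$ has cotype $q$ with constant at most $CA$.
\end{lemma}

\begin{proof}
For $t>0$, let $E(t,\mu)=\sup_{l\geq1}(P_l(\mu)^2-tl)_+$. Consider a
nonempty set $J$ of indices and integers $l_j$ for $j\in J$, with sum $l$.
By \eqref{eq:admissible} and Jensen's inequality,
\[
 \sum_{j\in J}\bigl(P_{l_j}(\mu_j)^2-tl_j\bigr)
 \leq\E\bigl[P_l(A\Sigma)^2-tl\bigr]\leq\E E(t,A\Sigma).
\]
Hence $\sum_jE(t,\mu_j)\leq\E E(t,A\Sigma)$. It remains to show that
$\int_0^\infty E(t,\mu)t^{q/2-2}\,dt$ is comparable to
$\norm{(P_l(\mu))}_*^q$. With both sums taken over powers of $2$, we have
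\[
 \frac12\sum_ltl\,\1_{\{P_l(\mu)^2\geq2tl\}}
 \leq E(t,\mu)\leq\sum_l\bigl(P_l(\mu)^2-tl/2\bigr)_+ .
\]
The left inequality follows by considering the largest $l$ that contributes,
and the right one by rounding $l$ up to a power of $2$. On either side, the
integral of the $l$-th term against $t^{q/2-2}\,dt$ is a constant multiple
of $l^{1-q/2}P_l(\mu)^q$.
\end{proof}

We verify admissibility with the classical Riesz products
\[
 \mathsf R_\sigma(u)=\operatorname{Im}\prod_j(1+i\sigma_ju_j),
\]
which are applied to Lipschitz functions in \cite[Lemma~2.3]{CL}. On the
Euclidean unit ball, every subproduct has modulus at most $\sqrt e<2$.
Therefore, for $u,u'$ in this ball,
\begin{equation}\label{eq:riesz}
 \E[\sigma_j\mathsf R_\sigma(u)]=u_j,\qquad
 |\mathsf R_\sigma(u)|\leq2,\qquad
 |\mathsf R_\sigma(u)-\mathsf R_\sigma(u')|\leq2\sum_j|u_j-u_j'| .
\end{equation}
Also $\mathsf R_\sigma(0)=0$.

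\subsection{Localization by random boxes}\label{sec:boxes}

For $q>2$, the Gaussian kernel $\Phi$ varies too quickly between adjacent
points, so we localize in a different way. Put $\beta=q+1$ and fix
$0<\rho\leq1$. Let $\psi\in C^1(\T)$ be the probability density that is
proportional to $\cos^q(2\pi t)$ for $|t|\leq1/4$ and vanishes elsewhere.
Under $\Pp_x$, let $y_1,\ldots,y_n$ be independent. Each $y_i$ is a blank
symbol with probability $1-\rho$, and otherwise has density
$\psi(\cdot-x_i)$. The Gaussian observation $w$ of $x$ is taken independent
of $y$. For $z\in V$ and $Z\subseteq V$, define
\[
 \Bx(z)=\{y:\ |y_i-z_i|\leq\tfrac14\text{ for every nonblank }y_i\},\qquad
 Z(y)=\{z\in Z:y\in\Bx(z)\}.
\]
The $i$-th condition fails with probability
$\rho\int_0^{|x_i-z_i|}\psi(\frac14-t)\,dt\geq c\rho|x_i-z_i|^\beta$. Thus,
for some $c_1=c_1(q)>0$,
\begin{equation}\label{eq:box-tail}
 \Pp_z(y\in\Bx(z))=1,\qquad
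 \Pp_x(y\in\Bx(z))\leq\exp\bigl(-c_1\rho\norm{x-z}_\beta^\beta\bigr),
\end{equation}
where $\norm{x-z}_\beta^\beta=\sum_i|x_i-z_i|^\beta$.

The following estimate resembles the bound of O'Donnell and Servedio
\cite{OS} for the linear Fourier coefficients of a decision tree.

\begin{lemma}\label{lem:boxes}
If $|Z|\leq l$, $|\phi|\leq1$, and $x,x'$ are adjacent, then
\begin{equation}\label{eq:bl}
 |\E_x\phi(Z(y))-\E_{x'}\phi(Z(y))|
 \leq b_l:=\min\Bigl\{2,\ \frac{C(\rho n)^{1/q}l^{\alpha/2}}m\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Psi(x)=\E_x\phi(Z(y))$ is defined and $C^1$ on $\T^n$. Let
$s_i=-(\psi'/\psi)(y_i-x_i)$ if $y_i$ is nonblank, and $s_i=0$ otherwise.
Then $\E_xs_i=0$ and $\partial_i\Psi(x)=\E_x[\phi(Z(y))s_i]$. Since
$|\psi'/\psi|^q\psi$ is bounded on $\{\psi>0\}$, we also have
$\E_x|s_i|^q\leq C\rho$.

Let $\xi_1,\ldots,\xi_n$ be the martingale differences of $\phi(Z(y))$
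obtained by revealing $y_1,\ldots,y_n$ in order. Then
$\partial_i\Psi(x)=\E_x[\xi_is_i]$ and $\sum_i\E_x\xi_i^2\leq1$. Let $Z_i$ be
the set of $z\in Z$ for which the first $i$ conditions of $\Bx(z)$ hold, and
let $E_i$ be the event $Z_i\neq Z_{i-1}$. At most $l$ of these events occur.
By independence, the value of the martingale at time $i$ is a function of
$Z_i$. So, given $y_1,\ldots,y_{i-1}$, the variable $\xi_i$ has mean zero
and is constant off $E_i$. It follows that
$\E_x|\xi_i|\leq2\E_x[|\xi_i|\1_{E_i}]$, and the Cauchy--Schwarz inequality
gives $\sum_i\E_x|\xi_i|\leq2\sqrt l$. By H\"older's inequality,
\[
 \sum_i|\partial_i\Psi(x)|
 \leq\Bigl(\sum_i\E_x|\xi_i|\Bigr)^\alpha
 \Bigl(\sum_i\E_x\xi_i^2\Bigr)^{1/q}
 \Bigl(\sum_i\E_x|s_i|^q\Bigr)^{1/q}
 \leq Cl^{\alpha/2}(\rho n)^{1/q}.
\]
Integrate along a shortest segment from $x$ to $x'$.
\end{proof}

Fix further parameters $0<\theta,\eta\leq1$ and $l_*\geq2$. We define three
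classes of test functions $f(x)=\E_x\phi$ on $V$. In each class, $Z$ is an
arbitrary subset of $V$ with $|Z|\leq l$, and $\phi$ is real and measurable.
\begin{itemize}
\item \emph{Localized:} $\phi=\phi(Z(y),w_S)$, where $|S|\leq l$,
$|\phi|\leq1$, and $\phi(\emptyset,\cdot)=0$.
\item \emph{Thin:} $\phi=\phi(Z(y),w_S)$, where $|S|\leq\theta l$ and
$|\phi|\leq1$.
\item \emph{Rough:} $\phi=\phi(Z(y),x)$, where $|\phi|\leq\eta$ and
$|\phi(\omega,x)-\phi(\omega,x')|\leq\sqrt l/m$ for all $\omega\subseteq Z$
and all adjacent $x,x'$.
\end{itemize}
Let $\Ploc_l(\mu)$, $\Pthin_l(\mu)$, and $\Prough_l(\mu)$ be the suprema of
$\ip f\mu$ over the respective classes. Set
\[
 \Ptail_l(\mu)=\min\{1,l/l_*\}\norm\mu_1,\qquad
 Q_l=\Pthin_l+\Prough_l+\Ptail_l,
\]
and
\begin{equation}\label{eq:Xi}
 R_*=\Bigl(\frac{\log l_*}{c_1\rho}\Bigr)^{1/\beta},\qquad
 \Xi=\max\Bigl\{4^q,\ \frac1\theta\Bigl(\frac{2\pi R_*}\eta\Bigr)^\beta\Bigr\}.
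\end{equation}

\begin{lemma}\label{lem:localization}
The sequences $(\Ploc_l)$ and $(Q_l)$ are $2$-admissible. Moreover, if
$l_j\leq k$ for all $j$ and $l=\sum_jl_j\geq\Xi k^{\beta/2}$, then
\begin{equation}\label{eq:localization}
 \Bigl(\sum_j\Ploc_{l_j}(\mu_j)^2\Bigr)^{1/2}\leq C\,\E Q_l(\Sigma).
\end{equation}
\end{lemma}

\begin{proof}
Take test functions $f_j=\E_x\phi_j$ of index $l_j$ from one of the three
classes, with associated sets $Z_j$ and, where present, $S_j$. Let
$a_j\geq0$ satisfy $\sum_ja_j^2=1$. We must bound $\sum_ja_j\ip{f_j}{\mu_j}$.
Put $Z=\bigcup_jZ_j$. Since $Z_j(y)=Z(y)\cap Z_j$, we may regard every
$\phi_j$ as depending on $\omega=Z(y)$.

In the localized and thin cases, let
$F_\sigma(x)=\E_x\mathsf R_\sigma((a_j\phi_j)_j)$. In the rough case, let
$F_\sigma(x)=\eta\,\E_x\mathsf R_\sigma((a_j\phi_j/\eta)_j)$. By
\eqref{eq:riesz} and $\sum_ja_j\sqrt{l_j}\leq\sqrt l$, the function
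$F_\sigma/2$ belongs to the same class with index $l$, and
\[
 \sum_ja_j\ip{f_j}{\mu_j}=\E_\sigma\ip{F_\sigma}\Sigma .
\]
So these three sequences are $2$-admissible. The same is true of
$(\Ptail_l)$ by \eqref{eq:L1-cotype}, and hence of $(Q_l)$.

We now prove \eqref{eq:localization}, so the $f_j$ are localized.

\emph{Freezing the rarely used coordinates.} Put
$t_i=\sum_{j:\,i\in S_j}a_j^2$. Then $\sum_it_i\leq k$, so the set
$T=\{i:t_i>k/(\theta l)\}$ has at most $\theta l$ elements. For each
nonempty $\omega\subseteq Z$, choose a point $z_\omega\in\omega$. Let
$x^\omega$ agree with $x$ on $T$ and with $z_\omega$ off $T$. Write
$\bar\phi_j(\omega,x)$ for the average of $\phi_j(\omega,w_{S_j})$ over a
Gaussian observation $w$ of $x$, and define
\[
 u_j(\omega,x)=\bar\phi_j(\omega,x)-\bar\phi_j(\omega,x^\omega),\qquad
 \Delta(\omega,x)=\Bigl(\sum_ja_j^2\,d_{S_j\setminus T}(x,z_\omega)^2\Bigr)^{1/2}.
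\]
For $\omega=\emptyset$, where $\phi_j$ vanishes, put $x^\omega=x$ and
$u_j=\Delta=0$. By \eqref{eq:gauss},
\begin{equation}\label{eq:uj}
 |u_j|\leq2,\qquad \sum_ja_j^2u_j^2\leq\Delta^2,\qquad
 |u_j(\omega,x)-u_j(\omega,x')|\leq2d_{S_j}(x,x').
\end{equation}
Let $\chi=\min\{1,(2-\Delta/\eta)_+\}$. We split
$f_j=f_j^1+f_j^2+f_j^3$, where, with $\omega=Z(y)$,
\[
 f_j^1(x)=\E_x\bar\phi_j(\omega,x^\omega),\qquad
 f_j^2(x)=\E_x[\chi u_j],\qquad
 f_j^3(x)=\E_x[(1-\chi)u_j].
\]

\emph{The first part is thin.} Averaging the coordinates of $w$ off $T$
over an observation of $z_\omega$ gives
$f_j^1(x)=\E_x\phi_j'(Z(y),w_T)$, with $|\phi_j'|\leq1$. The sets $Z$ and $T$
do not depend on $j$. The Riesz product of the $a_j\phi_j'$ is therefore
twice a thin function of index $l$, and
\[
 \sum_ja_j\ip{f_j^1}{\mu_j}\leq2\,\E\Pthin_l(\Sigma).
\]

\emph{The second part is rough.} Let
\[
 \phi_\sigma(\omega,x)=2\eta\chi\,\mathsf R_\sigma\bigl((a_ju_j/(2\eta))_j\bigr).
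\]
Where $\chi>0$, the argument of $\mathsf R_\sigma$ lies in the unit ball, by
\eqref{eq:uj}. Thus $|\phi_\sigma|\leq4\eta$ and
$\E_\sigma[\sigma_j\phi_\sigma]=\chi a_ju_j$. For adjacent $x,x'$, we have
\[
 |\Delta(\omega,x)-\Delta(\omega,x')|\leq\frac{2\pi\sqrt l}m,\qquad
 \sum_ja_j|u_j(\omega,x)-u_j(\omega,x')|\leq\frac{4\pi\sqrt l}m .
\]
Suppose that $\chi(\omega,x)\geq\chi(\omega,x')$. First change the factor
$\chi$, keeping the Riesz product at $x$. Then change the Riesz product,
which is needed only if $\chi>0$ at both points. By \eqref{eq:riesz}, each
change costs at most $8\pi\sqrt l/m$. Hence $\E_x\phi_\sigma/(16\pi)$ is rough
of index $l$, and
\[
 \sum_ja_j\ip{f_j^2}{\mu_j}\leq16\pi\,\E\Prough_l(\Sigma).
\]

\emph{The third part is small.} For $\omega\neq\emptyset$, H\"older's
inequality and the definition of $T$ give
\[
 \Delta(\omega,x)^2\leq4\pi^2\sum_{i\notin T}t_i|x_i-(z_\omega)_i|^2
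 \leq4\pi^2k(\theta l)^{-2/\beta}\norm{x-z_\omega}_\beta^2 .
\]
Since $l\geq\Xi k^{\beta/2}$, it follows that $\chi=1$ whenever
$\norm{x-z_\omega}_\beta\leq R_*$. Thus $\chi<1$ implies that $y\in\Bx(z)$
for some $z\in Z$ with $\norm{x-z}_\beta>R_*$. By \eqref{eq:box-tail} and
\eqref{eq:Xi}, this event has probability at most $\min\{1,l/l_*\}$. So
$|f_j^3|\leq2\min\{1,l/l_*\}$, and \eqref{eq:L1-cotype} gives
\[
 \sum_ja_j\ip{f_j^3}{\mu_j}\leq4\,\E\Ptail_l(\Sigma).
\]
Adding the three estimates proves \eqref{eq:localization}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In this section $K$, $\tau$, and $\Lambda_q=\Lambda_q(m,n)$ are as in
\eqref{eq:Lambda}.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Here $K=m/\sqrt n$. By \eqref{eq:long} and
Proposition~\ref{prop:iteration} with $d=n$ and $t=m/2$,
\[
 \Gamma_q^{(p)}(X;m,n)\leq12(2B)^r\Bigl(1+\frac HK\Bigr).
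\]
If $q>2$, take $H=4K$. Then $\log n/\log H\leq\tau$, so
$r\leq1+\Lambda_q/\log(1+\alpha/2)$.

If $q=2$, take $H=4\max\{K,e^{\sqrt{\log n}}\}$. Then $r\leq1+2\Lambda_2$.
When $K\geq e^{\sqrt{\log n}}$ we have $H/K=4$. Otherwise
$\tau\geq\frac12\sqrt{\log n}$, and so $H/K\leq4e^{2\Lambda_2}$. The stated
bound follows in every case.
\end{proof}

\subsection{Lower-bound constructions}

Fix $n\geq2$ and an even $m\geq2$. We build a norm on $\R^V$ in which
opposite points are far apart and adjacent points are unusually close.
Constants in this subsection depend only on $q$.

\begin{lemma}\label{lem:lower-2}
There is a norm on $\R^V$ with cotype $2$ constant at most $6$ such that
$\norm{\delta_x-\delta_{x'}}\geq1$ for opposite points, and
$\norm{\delta_x-\delta_{x'}}\leq Ce^{-c\Lambda_2}\sqrt n/m$ for adjacent
points.
\end{lemma}

\begin{proof}
Let $r\geq0$ be the largest integer with $(2^{6r+8}K^4)^r\leq n$. Maximality
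gives $\log n\leq C((r+1)^2+(r+1)\log(2K))$, so $r+1\geq c\Lambda_2$. In
Section~\ref{sec:regularity}, take
\[
 R=2^{r+1},\qquad\eta=2^{-r}/K .
\]
Then $L=2^{6r+8}K^4$ and $L^r\leq n$. Define
\[
 \norm\mu=\eta\norm\mu_1+\sum_{h=0}^\infty2^{-h}W_{L^h}(\mu).
\]
By the triangle inequality in $\ell_2$, \eqref{eq:L1-cotype}, and
\eqref{eq:W-cotype},
\[
 \Bigl(\sum_j\norm{\mu_j}^2\Bigr)^{1/2}
 \leq2\,\E\Bigl[3\eta\norm\Sigma_1+\sum_{h=0}^\infty2^{-h}W_{L^{h+1}}(\Sigma)\Bigr]
 \leq6\,\E\norm\Sigma .
\]

Suppose that $x,x'$ are opposite in coordinate $j$. As $\Phi(x)$ and
$\Phi(x')$ are unit vectors, \eqref{eq:gauss} gives
\[
 \norm{\delta_x-\delta_{x'}}\geq\norm{U_{\{j\}}(\delta_x-\delta_{x'})}
 \geq\int|\zeta_{\{j\}}(x,w)-\zeta_{\{j\}}(x',w)|\,dw=2\,\Pp(|g|\leq1)>1 .
\]
If $x,x'$ are adjacent, then
$\norm{\Phi(x)-\Phi(x')}\leq\sqrt2\,d_{[n]}(x,x')/R$, and hence
\[
 W_k(\delta_x-\delta_{x'})
 \leq\frac{2\pi}m\Bigl(\sqrt{\min\{k,n\}}+\frac{\sqrt{2n}}R\Bigr).
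\]
Since $L\geq16$ and $L^r\leq n$, we have
$\sum_h2^{-h}\sqrt{\min\{L^h,n\}}\leq3\cdot2^{-r}\sqrt n$. Also
$\eta\leq2^{-r}\sqrt n/m$. Altogether,
$\norm{\delta_x-\delta_{x'}}\leq30\cdot2^{-r}\sqrt n/m$.
\end{proof}

\begin{lemma}\label{lem:lower-q}
Let $q>2$. There is a norm on $\R^V$ with cotype $q$ constant at most $C$
such that $\norm{\delta_x-\delta_{x'}}\geq1/2$ for opposite points, and
$\norm{\delta_x-\delta_{x'}}\leq Ce^{-c\Lambda_q}n^{1/q}/m$ for adjacent
points.
\end{lemma}

\begin{proof}
\emph{Parameters.} Let $r\geq0$ be an integer and put $A=2^r$. In
Section~\ref{sec:boxes}, take
\[
 \theta=A^{-2/\alpha},\qquad \eta=\frac{A^{-q/2}}K,\qquad
 l_*=(2AKn)^{2/\alpha},\qquad \rho=\frac{A^{-q}}{\log l_*} .
\]
Define $k_0=1$ and $k_{h+1}=\lceil\Xi k_h^{\beta/2}\rceil$. By
\eqref{eq:Xi}, $4^q\leq\Xi\leq(2AK\log(2n))^C$. Hence there is
$C_1=C_1(q)\geq2$ such that
\[
 \log k_r\leq C_1^{r+1}\log\bigl(2K\log(2n)\bigr).
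\]
Put $\tau'=\log n/\log(2K\log(2n))$. We choose $r$ to be the largest
nonnegative integer with $C_1^{r+1}\leq\tau'$, or $r=0$ if there is none.
In both cases $k_r\leq n$ and $r\geq c\log(1+\tau')-C$. Since
$\tau\leq\log n/\log2$,
\[
 \frac1{\tau'}=\frac1\tau+\frac{\log\log(2n)}{\log n}
 \leq\frac1\tau+\frac C{\sqrt\tau}.
\]
So $1+\tau'\geq c\sqrt{1+\tau}$, and therefore $r\geq c\Lambda_q-C$.

\emph{The norm and its cotype.} Define
\[
 P_l=Q_l+\sum_{h=0}^\infty2^{-h}\Ploc_{\min\{l,k_h\}},\qquad
 \norm\mu=\norm{(P_l(\mu))}_* .
\]
This is a norm, because $\Ptail_l\leq P_l\leq5\norm{\cdot}_1$. Given $(\mu_j)$
and $(l_j)$ with $l=\sum_jl_j$, fix $h$ and put $l_j'=\min\{l_j,k_h\}$. If
$\sum_jl_j'\leq k_{h+1}$, use the admissibility of $(\Ploc_l)$. Otherwise use
\eqref{eq:localization} with $k=k_h$. In either case,
\[
 \Bigl(\sum_j\Ploc_{l_j'}(\mu_j)^2\Bigr)^{1/2}
 \leq2\,\E\Ploc_{\min\{l,k_{h+1}\}}(\Sigma)+C\,\E Q_l(\Sigma).
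\]
Summing with the weights $2^{-h}$, and using the admissibility of $(Q_l)$,
shows that $(P_l)$ is $C$-admissible. Lemma~\ref{lem:graded} now gives the
cotype bound.

\emph{Opposite points.} If $x,x'$ are opposite in coordinate $j$, take
$Z=\{x\}$ and $S=\{j\}$. Let $\phi$ be the indicator of the event that
$y\in\Bx(x)$ and $\operatorname{Re}(e^{-2\pi ix_j}w_j)>0$. The resulting
function $f$ is localized of index $1$. It satisfies $f(x)=\Pp(g>-1)$ and
$f(x')\leq\Pp(g>1)$. Hence
$\norm{\delta_x-\delta_{x'}}\geq\Pp(|g|\leq1)>1/2$.

\emph{Adjacent points.} Let $\mu=\delta_x-\delta_{x'}$ with $x,x'$ adjacent.
Change the law of $y$ by Lemma~\ref{lem:boxes}, and then change the remaining
variable. This gives
\begin{align*}
 \Ploc_{\min\{l,k_h\}}(\mu)&\leq b_l+\frac{2\pi}m\sqrt{\min\{l,k_h,n\}},&
 \Pthin_l(\mu)&\leq b_l+\frac{2\pi}m\sqrt{\theta\min\{l,n/\theta\}},\\
 \Prough_l(\mu)&\leq b_l+\frac1m\sqrt{\min\{l,4\eta^2m^2\}},&
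 \Ptail_l(\mu)&\leq2\sqrt{\min\{l,l_*\}/l_*}.
\end{align*}
Summing geometric series shows that
$\|(\sqrt{\min\{l,k\}})_l\|_*\leq Ck^{1/q}$ for every real $k>0$. Splitting
the sum at $l_*$ in \eqref{eq:bl} gives
$\norm{(b_l)}_*\leq C(\rho n\log l_*)^{1/q}/m+Cl_*^{-\alpha/2}$. Therefore
\[
 \norm\mu\leq\frac Cm\Bigl((\rho n\log l_*)^{1/q}+ml_*^{-\alpha/2}
 +\theta^{\alpha/2}n^{1/q}+(\eta m)^{2/q}
 +\sum_{h=0}^\infty2^{-h}\min\{k_h,n\}^{1/q}\Bigr).
\]
Since $m\leq K\sqrt n$, each of the first four terms in parentheses is at
most $n^{1/q}/A$. The last is at most $3n^{1/q}/A$, because
$k_{h+1}\geq4^qk_h$ and $k_r\leq n$. As $A=2^r\geq ce^{c\Lambda_q}$, the
proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Let $E_{m,n}$ be the finite-dimensional space given by
Lemma~\ref{lem:lower-2} if $q=2$, and by Lemma~\ref{lem:lower-q} if $q>2$.
Let $X_q$ be the $\ell_q$-sum of the $E_{m,n}$ over all $n\geq2$ and all even
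$m\geq2$. It is separable and reflexive. Summing the $q$-th powers of
\eqref{eq:cotype} over the summands shows that it has cotype $q$. Apply
\eqref{eq:metric-cotype} to the map $x\mapsto\delta_x\in E_{m,n}$. With
$\Gamma=\Gamma_q^{(p)}(X_q;m,n)$, we get
\[
 \tfrac12n^{1/p}\leq\Gamma mn^{1/p-1/q}\cdot Ce^{-c\Lambda_q}\frac{n^{1/q}}m .
\]
Thus $\Gamma\geq e^{c\Lambda_q}/(2C)$.
\end{proof}

\subsection{The optimal scale}

\begin{proof}[Proof of Corollary~\ref{cor:scale}]
Let $m$ be the least even integer with $m\geq n^{1/2+\kappa}$. Then
$m\leq3n^{1/2+\kappa}$ and $\tau\leq1/\kappa$, so
$e^{\Lambda_q}\leq\mathsf G_q(\kappa)$. Theorem~\ref{thm:main}(i) gives the
first assertion.

If $n$ is large in terms of $\kappa$, then every even $m\leq n^{1/2+\kappa}$
satisfies $\min\{\tau,\sqrt{\log n}\}\geq1/(2\kappa)$. Hence
$e^{\Lambda_q}\geq\mathsf G_q(\kappa)^{1/2}$, and
Theorem~\ref{thm:main}(ii) gives the second assertion. Since
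$\mathsf G_q(\kappa)\to\infty$ as $\kappa\to0$, it applies to every fixed
$\Gamma$ with a suitable $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two-term}]
Apply Proposition~\ref{prop:iteration} with $d=\min\{n,m^2\}$,
$H=4m^\kappa$, and $t=m/2$. Then $r\leq1+4/\kappa$,
$md^{-1/q}\leq mn^{-1/q}+m^\alpha$, and $d^{\alpha/2}\leq m^\alpha$. Together
with \eqref{eq:long}, this proves \eqref{eq:two-term}.

If \eqref{eq:two-term} held in $X_q$ with $\kappa=0$, then
$\Gamma_q^{(p)}(X_q;m,m^2)$ would be bounded in $m$. This contradicts
Theorem~\ref{thm:main}(ii), since $\Lambda_q(m,m^2)\to\infty$.

Finally, let $\iota$ be a bi-Lipschitz embedding of
$(c_0,\norm{x-y}_\infty^\vartheta)$ into a space of cotype $q$. Take $n=m^2$,
and compose $\iota$ with the map
$x\mapsto(e^{2\pi ix_j/m})_{j\leq n}$ from $\Z_m^n$ into
$\ell_\infty^{2n}\subseteq c_0$. The long increments of the composition are
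bounded below, and its short increments are $O(m^{-\vartheta})$. So
\eqref{eq:two-term} gives $1=O(m^{\alpha+\kappa-\vartheta})$ as
$m\to\infty$, for every $\kappa>0$. Hence $\vartheta\leq\alpha=1-2/q$.
\end{proof}

\end{document}
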